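\documentclass[a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}

{\theoremstyle{definition}\newtheorem{definition}{Definition}[section]
\newtheorem{remark}[definition]{Remark}}
\newtheorem{proposition}[definition]{Proposition}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{corollary}[definition]{Corollary}

\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\Inn}{\operatorname{Inn}}
\newcommand{\Out}{\operatorname{Out}}
\newcommand{\oOut}{\overline{\operatorname{Out}}\,}
\newcommand{\Ad}{\operatorname{Ad}}
\newcommand{\id}{\operatorname{id}}
\newcommand{\Sep}{\operatorname{Sep}}
\newcommand{\Homeo}{\operatorname{Homeo}_+(S^1)}
\newcommand{\M}{\operatorname{M}}
\newcommand{\B}{\operatorname{B}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cG}{\mathcal{G}}
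\newcommand{\cL}{\mathcal{L}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\be}{\beta}
\newcommand{\si}{\sigma}
\newcommand{\eps}{\varepsilon}

\begin{document}
\begin{center}
{\LARGE\bf Realization of all Polish groups as symmetry groups of II$_1$ factors and an obstruction for full factors}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
\noindent We prove that every Polish group is isomorphic with the group of automorphisms modulo approximately inner automorphisms of a II$_1$ factor, and in fact of continuum many non stably isomorphic ones. The word `approximately' cannot be removed: the group of orientation preserving homeomorphisms of the circle is not the outer automorphism group of any II$_1$ factor with separable predual, even as an abstract group. Along the way, we show that every Polish group is a quotient of a closed subgroup of the unitary group, which answers a question of Kechris.
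\end{abstract}

\section*{Introduction}

Let $M$ be a II$_1$ factor with separable predual. Its symmetries are recorded by the following three groups.
\begin{enumerate}
\item The {\it automorphism group} $\Aut M$, which is Polish for pointwise convergence in $\|\cdot\|_2$.
\item The {\it outer automorphism group} $\Out M=\Aut M/\Inn M$.
\item The Polish group $\oOut M=\Aut M/\,\overline{\Inn M}$, which is the largest Hausdorff quotient of $\Out M$.
\end{enumerate}
The last two coincide exactly when $M$ is \emph{full}, i.e.\ when $\Inn M$ is closed. In \cite{PV1}, Popa and Vaes realized every finitely presented group as $\Out M$ for a continuous family of non stably isomorphic full factors, and asked which Polish groups are of the form $\Out M$ with $M$ full. We show that all Polish groups occur as $\oOut M$, and that not all of them occur as $\Out M$.

\subsubsection*{Realization of Polish groups}

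The first computations of $\Out M$ are due to Ioana, Peterson and Popa \cite{IPP}, who obtained all compact abelian groups. After \cite{PV1} came all countable groups \cite{V1} and all compact groups \cite{FV}. By \cite{Dep,PV2}, the centralizer of any ergodic probability measure preserving action occurs, and Vaes proved in \cite{V2} that these \emph{centralizer groups} include all locally compact second countable groups. This is the best result so far; see \cite{NV}, where its type III$_1$ counterpart is established. All these groups are closed subgroups of the unitary group of a Hilbert space.

Since $\Aut M$ is itself such a subgroup, a realization of all Polish groups as $\oOut M$ has to settle the following question of Kechris (see \cite{Usp}): is every Polish group a quotient of a closed subgroup of the unitary group? The abelian case was proved by Gao and Pestov \cite{GP}, and Uspenskij \cite{Usp} proposed to approach the general case through actions on metric spaces of $L^1$-type. We obtain a positive answer from an action on a CAT(0) cube complex with weighted hyperplanes.

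The construction writes a given Polish group as $\cG/\overline{N}$, where $\cG$ acts on a probability space and $N$ is a countable normal subgroup. We make $N$ inner by taking a crossed product. To exclude unwanted automorphisms, we use a generalized Bernoulli action as in \cite{PV1,PV2}, but with amalgamated free products instead of tensor products. Here we rely on \cite{IPP} and on the property~(T) groups of Chifan, Ioana, Osin and Sun \cite{CIOS}. The automorphisms that remain are analyzed by an argument in the spirit of de Finetti's theorem, which attaches to each of them a spectral measure on $\cG$.

\subsubsection*{An obstruction for full factors}

To our knowledge, no Polish group was known not to be the outer automorphism group of a full II$_1$ factor. We use the spectral gap theorems of Connes \cite{C3} and Jones \cite{Jon} to map a neighborhood of the identity in $\Out M$ to a Hilbert space, in a way that separates points at arbitrarily small scales. Such maps cannot exist in the presence of the interlaced configurations that Kalton \cite{Kal} used in Banach space theory. This excludes $c_0$ and $\Homeo$. For a related pathology of homeomorphism groups, see \cite{Meg}.

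We do not obtain a characterization of the groups $\Out M$ with $M$ full. We do show that they need not embed in the unitary group.

\subsubsection*{Organization of the paper}

The results are stated in Section \ref{sec.main}, and Section \ref{sec.gen} lists the rigidity theorems that we quote. The group $\cG$ is constructed in Section \ref{sec.cover} and the II$_1$ factors in Section \ref{sec.rigid}. Their symmetry groups are computed in Section \ref{sec.comp}. Sections \ref{sec.obstr} and \ref{sec.ex} deal with full factors and can be read independently of the others.

\section{Statement of the main results}\label{sec.main}

\subsection{Realization of Polish groups}

\begin{theorem}\label{thm.main}
Let $G$ be any Polish group. There are $2^{\aleph_0}$ pairwise non stably isomorphic II$_1$ factors $M$ with separable predual such that $\oOut M\cong G$ as topological groups.
\end{theorem}

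The group theoretic part of the proof is most conveniently stated in the following terms.

\begin{definition}
A \emph{marking} of a tracial von Neumann algebra $P$ is a countable set $\Theta$ of trace preserving isomorphisms $\theta:D_\theta\to R_\theta$ between von Neumann subalgebras of $P$. We denote by $\Aut(P,\Theta)$ the closed subgroup of all $\al\in\Aut P$ such that $\al(D_\theta)=D_\theta$ and $\al\circ\theta=\theta\circ\al|_{D_\theta}$ for every $\theta\in\Theta$.
\end{definition}

\begin{theorem}\label{thm.cover}
Let $G$ be a Polish group. There exist an abelian tracial von Neumann algebra $A_0$, a marking $\Theta_0$ and a countable normal subgroup $N$ of $\cG:=\Aut(A_0,\Theta_0)$ with the following properties.
\begin{enumerate}
\item $\cG/\overline N\cong G$ as topological groups.
\item $N$ has the Haagerup property. Every element of $N$ has an open centralizer in $\cG$, and the centralizer of $N$ in $\cG$ is trivial.
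\item $N$ is an increasing union of nontrivial finitely generated ICC subgroups $K_l$. For every $l$, there is a sequence $(c_{l,i})_i$ in $N$ that centralizes $K_l$ and satisfies $c_{l,i}\,n\,c_{l,i}^{-1}\to\infty$ as $i\to\infty$, for all $n\in N-K_l$. Moreover, $c_{l,i}\to e$ in $\cG$ as $l\to\infty$, uniformly in $i$.
\end{enumerate}
\end{theorem}

Representing $\cG$ on $L^2(A_0)$, we get the answer to Kechris' question.

\begin{corollary}
Every Polish group is a topological quotient of a closed subgroup of the unitary group of a separable Hilbert space.
\end{corollary}

\subsection{Outer automorphism groups of full factors}

Theorem \ref{thm.main} becomes false when $\oOut M$ is replaced by $\Out M$.

\begin{theorem}\label{thm.obstr}
Let $M$ be a II$_1$ factor with separable predual.
\begin{enumerate}
\item If $M$ is full, no subgroup of $\Out M$ is topologically isomorphic with the Banach space $c_0$.
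\item If $M$ is full, every group homomorphism $\Homeo\to\Out M$ is trivial.
\item Whether or not $M$ is full, $\Out M$ and $\Homeo$ are not isomorphic as abstract groups.
\end{enumerate}
\end{theorem}

Nevertheless, full factors give more than the centralizer groups.

\begin{proposition}\label{prop.exotic}
There is a full II$_1$ factor $M$ with separable predual such that $\Out M$ has no faithful continuous unitary representation.
\end{proposition}

\subsection{Conventions}

A tracial von Neumann algebra has separable predual and carries a faithful normal tracial state $\tau$, which its automorphisms are required to preserve. We write $\ot$ for the von Neumann tensor product, $\cL(N)$ for a group von Neumann algebra and $P^n=\M_n(\C)\ot P$. A sequence in a countable set tends to infinity if it takes every value only finitely many times.

\section{Rigid subfactors and approximately inner automorphisms}\label{sec.gen}

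Following Popa \cite{P1}, for $Q\subset pM^np$ and $P\subset M$ we write $Q\prec P$ if there exist a possibly non-unital normal $*$-homomorphism $\psi:Q\to P^k$ and a nonzero partial isometry $v\in p(\M_{n,k}(\C)\ot M)\psi(1)$ with $xv=v\psi(x)$ for all $x\in Q$.

Let $Q\subset pM^np$ be a II$_1$ factor with property~(T). We use the following known facts.
\begin{itemize}
\item[(T1)] If $M=P\rtimes N$ and $N$ has the Haagerup property, then $Q\prec P$ (see \cite{CJ,P1}).
\item[(T2)] If $M$ is generated by an increasing sequence of subalgebras $P_k$, then $Q\prec P_k$ for some $k$ (see \cite{CJ,P1}).
\item[(T3)] If $M=M_1*_{M_0}M_2$, then $Q\prec M_1$ or $Q\prec M_2$ (\cite[Theorem 4.3]{IPP}).
\end{itemize}
Call a tracial von Neumann algebra $P$ \emph{soft} if no II$_1$ factor with property~(T) embeds in any $P^n$, unitally or not. Abelian algebras are soft, and softness passes to subalgebras and amplifications. By (T1)--(T3), it is preserved by crossed products with Haagerup groups, by increasing unions and by amalgamated free products.

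We also need two results on the position of subalgebras.
\begin{itemize}
\item[(P1)] Let $M=M_1*_{M_0}M_2$ and $Q\subset qM_2^kq$, with $Q\not\prec M_0$ inside $M_2$. Every $x\in qM^kq$ satisfying $Qx\subset xM_2^k$ belongs to $M_2^k$ (\cite[Theorem 1.1]{IPP}). This applies in particular when $x$ commutes with $Q$.
\item[(P2)] Let $M_1,M_2$ be II$_1$ factors and $Q\subset M_1\ot M_2$ a II$_1$ subfactor whose relative commutant is a factor. If $Q\prec M_2$, then $Q\subset M_2^s$ for some $s>0$ and some decomposition $M_1\ot M_2=M_1^{1/s}\ot M_2^s$ (\cite[Proposition 12]{OP}). Here the exponents denote amplifications, and for given $s$ the decomposition is canonical up to unitary conjugacy.
\end{itemize}

The next statement supplies the rigid groups.

\begin{theorem}[\cite{CIOS,DGO}]\label{thm.cios}
There exist a countable group $H$, a proper malnormal subgroup $F\subset H$ that is free of infinite rank, and $2^{\aleph_0}$ ICC groups $\Lambda$ with property~(T) such that the following holds. Every $\Lambda$ is an extension of $H$ by an abelian normal subgroup. The factors $\cL(\Lambda)$ are pairwise non stably isomorphic, have trivial fundamental group and have only inner automorphisms.
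\end{theorem}

Apart from the existence of $F$, this is \cite[Theorems 2.9 and 2.11, Corollary 2.12]{CIOS} with trivial prescribed outer automorphism group. There, $H$ is an infinite ICC non-parabolic subgroup of a relatively hyperbolic group. So $H$ is acylindrically hyperbolic \cite{Osi} and has no nontrivial finite normal subgroup. By \cite[Theorem 6.14 and Proposition 4.33]{DGO}, it contains a malnormal copy of $\F_2$. It is well known that $\F_2$ has malnormal subgroups of infinite rank.

Finally, we quote three theorems of Connes on a II$_1$ factor $M$.
\begin{itemize}
\item[(C1)] $\al\in\Aut M$ is approximately inner if, for all unitaries $w_1,\ldots,w_r\in M$ and $\eps>0$, there is a unit vector $\xi\in L^2(M)$ with $\|w_j\xi-\xi\al(w_j)\|_2\le\eps$ for all $j$ (\cite[Theorem 3.1]{C3}).
\item[(C2)] $M$ is full if and only if there are unitaries $w_1,\ldots,w_r$ and $\kappa>0$ such that $\|\xi-\tau(\xi)1\|_2\le\kappa\sum_j\|w_j\xi-\xi w_j\|_2$ for all $\xi\in L^2(M)$ (\cite[Theorem 2.1]{C3}). In that case, $\mathcal U(M)/\T\to\Inn M$ is a homeomorphism.
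\item[(C3)] If $\overline{\Inn M}/\Inn M$ is not abelian, then $M\cong M\ot R$, where $R$ is the hyperfinite II$_1$ factor (\cite[Theorem 2.2.1]{C2}).
\end{itemize}

\section{Polish groups and cube complexes}\label{sec.cover}

We prove Theorem \ref{thm.cover}. Fix a Polish group $G$, a compatible left invariant metric $d\le1$ and a countable dense subgroup $G_0$. Put $\delta_l=2^{1-l}$ for $l\ge1$.

We use the following standard facts on cube complexes (see \cite{BH,Che,Sag}). If all vertex links are flag complexes, the universal cover is CAT(0) and its $1$-skeleton is a median graph. A connected subcomplex whose links are full subcomplexes is $\pi_1$-injective. In the universal cover, a geodesic edge path from $x$ to $y$ crosses exactly the hyperplanes in the set $\Sep(x,y)$ of those separating $x$ from $y$, each of them once. Finite sets have finite convex hulls. If $x_0$ is the vertex of a convex set nearest to $x$, then $x_0$ lies on a geodesic from $x$ to any vertex of that set.

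\subsection{Construction of the complex}

We build cube complexes $Z_0\subset Z_1\subset\cdots$ with vertex set $G_0$, on which $G_0$ acts by extending left translation. Let $Z_0=G_0$. At step $l\ge1$, we choose a finite connected subcomplex $Y_l\subset Z_{l-1}$ containing $e$, as specified below. The set
$$U_l=\{h\in G\mid d(y,hy)\le\delta_l\ \text{for all vertices}\ y\in Y_l\}$$
is a neighborhood of $e$. Let $(h_{l,i})_i$ be a sequence in $U_l\cap G_0$ that takes every value in this set infinitely often. For every $g\in G_0$ and every $i$, attach to $Z_{l-1}$ a copy of $Y_l\times[0,1]$ by
$$(y,0)\mapsto gy\;,\qquad(y,1)\mapsto gh_{l,i}\,y\;.$$
The result is $Z_l$. The image of this copy is called the \emph{slab} $(g,l,i)$, and $g'\in G_0$ maps it onto the slab $(g'g,l,i)$. The new edges $\{y\}\times[0,1]$ are the \emph{vertical} edges of the slab. They are oriented from $0$ to $1$ and are said to have \emph{level} $l$ and \emph{type} $(l,i)$. Every edge is vertical in exactly one slab.

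Call a subcomplex \emph{saturated} if, together with an edge, it contains the slab in which that edge is vertical. The other edges of such a slab have lower level. So, by downward induction on the level, every finite connected subcomplex lies in a finite connected saturated one.

We take $Y_1=\{e\}$. Then $U_1=G$, so that $Z_1$ is a connected graph with infinitely many loops at $e$. For $l\ge2$, take a finite connected saturated subcomplex of $Z_{l-1}$ that contains $Y_{l-1}$ and the first $l$ cells of each $Z_k$, $k<l$, in fixed enumerations. Add to it two further loops of level $1$ at $e$. This is $Y_l$. The $Y_l$ are saturated, increase and exhaust $Z:=\bigcup_lZ_l$.

A cube lies in the slab of its edges of highest level. Hence the links of a saturated subcomplex are full subcomplexes. Passing from $Z_{l-1}$ to $Z_l$ therefore attaches to each link a family of cones over full subcomplexes, and this preserves the flag property. So the universal cover $X$ of $Z$ is CAT(0).

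Fix a vertex $o\in X$ above $e$. Let $\Gamma$ be the group of all lifts to $X$ of translations by $G_0$. It acts simply transitively on the vertices of $X$. The natural surjection $q:\Gamma\to G_0$ has kernel $N:=\pi_1(Z,e)$.

Opposite edges of a square have the same type and orientation. So every hyperplane of $X$ has a type, a level and a transverse orientation, all preserved by $\Gamma$. Two hyperplanes of the same level never cross. Those of level $l$ thus form the edges of a tree, on which $\Gamma$ acts without inversion. We denote its vertex set by $V_l$, its metric by $d_l$, and the image of a vertex $x\in X$ by $[x]_l$. Write $o_l=[o]_l$ and
$$\ell(\gamma)=\sum_l\delta_l\,d_l(o_l,\gamma o_l)\;.$$
The endpoints $gy$ and $gh_{l,i}y$ of an edge of level $l$ are at distance at most $\delta_l$ in $G$. Following a geodesic from $o$ to $\gamma o$, we find
\begin{equation}\label{eq.lip}
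d(e,q(\gamma))\le\ell(\gamma)\quad\text{for all}\ \gamma\in\Gamma\;.
\end{equation}

Lift the edge $\{e\}\times[0,1]$ of the slab $(e,l,i)$ to an edge starting at $o$, and write its endpoint as $t_{l,i}o$ with $t_{l,i}\in\Gamma$. Then $q(t_{l,i})=h_{l,i}$ and $\ell(t_{l,i})=\delta_l$. Suppose that $x$ is joined to $o$ by a path that projects into $Y_l$. Lifting the product of this path with $[0,1]$, we see that $x$ and $t_{l,i}x$ are joined by an edge of level $l$. Consequently, for every vertex $x\in X$ and every $k$,
\begin{equation}\label{eq.small}
t_{l,i}[x]_k=[x]_k\quad\text{for all sufficiently large $l$ and all $i$.}
\end{equation}

Let $L$ be the closure of $\Gamma$ in the group of permutations of $V:=\bigsqcup_lV_l$. Let $S\ni o$ be a finite convex set of vertices of $X$ and let $m$ exceed the levels of all edges of $S$. Denote by $L(S,m)$ the subgroup of $L$ that fixes $[x]_l$ for all $x\in S$ and $l<m$. These open subgroups form a neighborhood basis of $e$ in $L$.

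\begin{lemma}\label{lem.convex}
Put $W=\Gamma\cap L(S,m)$. The orbit $Wo$ is convex, and $W$ commutes with every $n\in N$ satisfying $no\in S$.
\end{lemma}
\begin{proof}
Let $\gamma\in W-\{e\}$ and $x\in S$. In the equality of symmetric differences
$$\Sep(o,x)\,\triangle\,\Sep(\gamma o,\gamma x)=\Sep(o,\gamma o)\,\triangle\,\Sep(x,\gamma x)\;,$$
the hyperplanes on the left have level $<m$ and those on the right have level $\ge m$. Hence $\Sep(x,\gamma x)=\Sep(o,\gamma o)$, and this set is disjoint from $\Sep(o,x)$.

Let $[o,o']$ be the first edge of a geodesic from $o$ to $\gamma o$. Its hyperplane $J$ has level $l\ge m$. The median $x'$ of $x$, $\gamma x$ and $o'$ is separated from $x$ by $J$ only. So every edge $[x,y]$ of $S$ bounds a square with $[x,x']$ and $[y,y']$. Since $S$ is connected and its edges have level $<l$, all these squares project into a single slab $(g,l,i)$, in which the edges $[x,x']$ are vertical and point in the same direction. Therefore $x\mapsto x'$ covers the translation by $gh_{l,i}^{\pm1}g^{-1}$. It follows that $x'=wx$ for all $x\in S$ and a single $w\in\Gamma$. Clearly $w\in W$.

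If $n\in N$ and $no\in S$, the edges $[o,wo]$ and $[no,wno]$ project to the same oriented edge of $Z$. Thus $nwo=wno$ and $nw=wn$.

Now repeat the argument for $w^{-1}\gamma\in W$. By induction on the length of the geodesic, all its vertices lie in $Wo$ and $\gamma$ commutes with $n$.
\end{proof}

\subsection{The covering group}

The function $\ell$ makes sense on $L$, with values in $[0,+\infty]$. It is symmetric and subadditive. So
$$\cG:=\{g\in L\mid\ell(g)<\infty\}$$
is a subgroup containing $\Gamma$.

\begin{lemma}\label{lem.marking}
There is an abelian tracial von Neumann algebra $A_0$ with a marking $\Theta_0$ such that $\cG\cong\Aut(A_0,\Theta_0)$. In the resulting topology, $g_j\to e$ if and only if $g_j\to e$ in $L$ and $\ell(g_j)\to0$.
\end{lemma}
\begin{proof}
Let $C_3$ be the group of cube roots of unity. Define random variables $s_v\in C_3$, $v\in V_l$, as follows. The variable $s_{o_l}$ is uniform. The ratios along the edges of the tree are independent of it and of each other. Each ratio is $1$ with probability $e^{-\delta_l}$ and is uniformly distributed otherwise. The resulting measure on $\Omega_l=C_3^{V_l}$ is invariant under tree automorphisms and under complex conjugation, and
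$$\tau(s_v\overline{s_w})=\exp(-\delta_ld_l(v,w))\;.$$
Put $\Omega=\prod_l\Omega_l$ and $I=\bigsqcup_{k\ge1}V^k$. We set
$$A_0=L^\infty(\T^I\times\Omega\times C_3)\;,$$
using Haar measure on $\T^I$ and $C_3$, whose coordinate functions we denote by $z_j$, $j\in I$, and by $r$.

The group $L$ acts by $g(z_j)=z_{gj}$ and $g(s_v)=s_{gv}$. Write $f_l=s_{o_l}$ and $b_l(g)=g(f_l)\overline{f_l}$. The $b_l(g)$ are independent, and $b_l(g)\ne1$ has probability at most $\delta_ld_l(o_l,go_l)$. So for $g\in\cG$, the product $b(g)=\prod_lb_l(g)$ is almost surely finite. The formula $g(r)=b(g)r$ then defines a faithful action of $\cG$ on $A_0$. Since $\tau(g(r)\overline r)=e^{-\ell(g)}$, the topology is as stated.

Let $\Theta_0$ consist of the following maps. The first two items adapt \cite[Section 5]{V2}.
\begin{enumerate}
\item[(a)] The diagonal automorphisms of $L^\infty(\T^I)$ given by a countable dense subgroup of $\Aut(L^\infty(\T))$.
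\item[(b)] The identity of $L^\infty(\T^O)$, for each $L$-orbit $O\subset I$. Also, for $k\ge2$ and each coordinate projection $p:V^k\to V$, the automorphism of $L^\infty(\T^{V\sqcup V^k})$ that fixes the $z_v$, $v\in V$, and maps $z_j$ to $z_jz_{p(j)}$ for $j\in V^k$.
\item[(c)] The embedding of $L^\infty(\T^V)$ given by $z_v\mapsto z_vs_v$.
\item[(d)] The automorphism of $L^\infty(\Omega\times C_3)$ that fixes the $s_v$ and multiplies $r$ by $e^{2\pi i/3}$, and the automorphism that maps $s_v$ to $\overline{s_v}$ and $r$ to $\overline r$.
\item[(e)] For each $l$, the identity of the algebra $D_l$ generated by $L^\infty(\prod_{k>l}\Omega_k)$ and $r_l:=r\,\overline{f_1\cdots f_l}$.
\end{enumerate}
Since $g(r_l)=r_l\prod_{k>l}b_k(g)$, the algebras $D_l$ are $\cG$-invariant. The other maps are visibly $\cG$-equivariant. So $\cG\subset\Aut(A_0,\Theta_0)$.

Conversely, let $\al\in\Aut(A_0,\Theta_0)$. An automorphism of $\T^I$ that commutes with all diagonal transformations is a permutation of the coordinates (\cite[Lemma 8.6]{PV2}, \cite[Lemma 5.2]{V2}). So by (a), $\al$ permutes the $z_j$. By (b), this permutation is induced by a permutation $g$ of $V$ that preserves all $L$-orbits of finite tuples. Hence $g\in L$. By (c), $\al(s_v)=s_{gv}$. By the first map in (d), $\al(r)=br$ for a unitary $b\in L^\infty(\Omega)$. By (e),
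$$b^{(l)}:=b\;\overline{b_1(g)\cdots b_l(g)}=\al(r_l)\overline{r_l}\in D_l\cap L^\infty(\Omega)=L^\infty\Bigl(\prod_{k>l}\Omega_k\Bigr)\;.$$
The conditional expectation of $b$ onto the first $l$ coordinates is thus $\tau(b^{(l)})\,b_1(g)\cdots b_l(g)$. It converges to $b$, so that $\tau(b^{(l)})\ne0$ for some $l$. For $m>l$, the factors in $b^{(l)}=b_{l+1}(g)\cdots b_m(g)\,b^{(m)}$ are independent, whence
$$0<|\tau(b^{(l)})|\le\exp\Bigl(-\sum_{l<k\le m}\delta_kd_k(o_k,go_k)\Bigr)\;.$$
Therefore $g\in\cG$. Replacing $\al$ by $g^{-1}\al$, we may assume that $g=e$. Then $b$ is measurable with respect to the tail $\si$-algebra and hence constant. We have $b^3=1$, and the second map in (d) gives $b=\overline b$. So $\al=\id$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.cover}]
{\bf $\Gamma$ is dense in $\cG$.} Let $g\in\cG$ and take $S,m,W$ as in Lemma \ref{lem.convex}. The set $\Gamma\cap gL(S,m)$ is a left coset of $W$, so its orbit of $o$ is convex. Choose $\gamma$ in this coset with $\gamma o$ nearest to $o$. For any $l$, the coset contains some $\gamma'$ with $\gamma'o_l=go_l$. Since $\gamma o$ lies on a geodesic from $o$ to $\gamma'o$, we get $d_l(\gamma o_l,go_l)\le d_l(o_l,go_l)$. Thus
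$$\gamma^{-1}g\in L(S,m)\quad\text{and}\quad\ell(\gamma^{-1}g)\le\sum_{l\ge m}\delta_ld_l(o_l,go_l)\;.$$
Letting $S$ and $m$ grow proves the density.

{\bf Property 1.} By \eqref{eq.lip}, $q$ extends to a continuous homomorphism $q:\cG\to G$. By \eqref{eq.small} and because $\ell(t_{l,i})=\delta_l$, we have $t_{l,i}\to e$ in $\cG$ as $l\to\infty$, uniformly in $i$. So the image of any neighborhood of $e$ contains some $U_l\cap G_0$, and its closure is a neighborhood of $e$. As both groups are Polish, $q$ is open and surjective.

If $q(g)=e$, take $\gamma_j\in\Gamma$ with $\gamma_j\to g$. Since $q(\gamma_j)\to e$, we find $t_j\to e$ among the $t_{l,i}$ with $q(t_j)=q(\gamma_j)$. Then $\gamma_jt_j^{-1}\in N$ and $\gamma_jt_j^{-1}\to g$. So the kernel of $q$ is $\overline N$.

{\bf Property 2.} By Lemma \ref{lem.convex}, each $n\in N$ is centralized by some $L(S,m)$. As $L=\Gamma L(S,m)$, it follows that $N$ is normal in $\cG$ and that its elements have open centralizers.

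Give the hyperplanes of type $(l,i)$ the weight $l+i$. The total weight of $\Sep(o,\gamma o)$ is a conditionally negative definite function on $\Gamma$. It is proper, because each vertex meets only finitely many edges of a given type. So $\Gamma$ and $N$ have the Haagerup property.

For $l\ge1$, let $(c_{l,i})_i$ be the subsequence of those $t_{l,i}$ for which $h_{l,i}=e$. Each $c_{l,i}$ belongs to $N$ and moves $o_l$ by one edge, without inversion. It therefore translates the tree $V_l$ along an axis through $o_l$, all of whose edges have the same type. Two such axes meet only in $o_l$. So an element $g\in\cG$ that centralizes $N$ fixes $o_l$. The same applies to $\gamma^{-1}g\gamma$ for all $\gamma\in\Gamma$, and hence $g=e$.

{\bf Property 3.} For $l\ge2$, put $K_l=\pi_1(Y_l,e)\subset N$. These groups are finitely generated and increase to $N$. They are ICC, since they have $\F_2$ as a free factor. The slab that defines $c_{l,i}$ is $Y_l\times S^1$, so $c_{l,i}$ centralizes $K_l$.

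Let $n\in N-K_l$ and $n'\in N$. Choose $m\ge l$ with $n,n'\in K_m$. For all but finitely many $i$, the slab that defines $c_{l,i}$ has no vertical edge in $Y_m$. Its union with $Y_m$ is saturated. So the fundamental group of this union, which is the HNN extension $\langle K_m,c_{l,i}\mid[c_{l,i},K_l]=e\rangle$, embeds in $N$. By Britton's lemma, $c_{l,i}nc_{l,i}^{-1}\notin K_m$, and in particular this element differs from $n'$. We already saw that $c_{l,i}\to e$ uniformly in $i$.
\end{proof}

\section{Strong rigidity for free Bernoulli actions with amalgamation}\label{sec.rigid}

\begin{theorem}\label{thm.rigid}
Let $N$ be a nontrivial ICC group with the Haagerup property, and let $P$ be a soft tracial von Neumann algebra containing $B=\cL(N)$. Let $\Theta$ be a marking of $P$ such that $\id_B\in\Theta$ and every $\theta\in\Theta$ extends $\id_B$. Assume that the restriction map $\Aut(P,\Theta)\to\Aut B$ is injective.

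Then there are $2^{\aleph_0}$ pairwise non stably isomorphic II$_1$ factors $M\supset P$, each with a continuous homomorphism $\Aut(P,\Theta)\to\Aut M:\be\mapsto\tilde\be$, such that the following holds.
\begin{enumerate}
\item $\tilde\be$ extends $\be$. The factor $M$ is generated by $P$ and a subalgebra of $B'\cap M$ on which every $\tilde\be$ is the identity.
\item Every automorphism of $M$ is of the form $(\Ad u)\circ\tilde\be$.
\item If $\tilde\be$ is approximately inner, there are $b_k\in B$ with $\|b_k\|_2\to1$ and $\|\be(x)b_k-b_kx\|_2\to0$ for all $x\in P$.
\end{enumerate}
\end{theorem}

We first replace $\Theta$ by a family of subalgebras. Put $P^+=\M_3(\C)\ot P$ and identify $B$ with $1\ot B$. Let $D_1,D_2,\ldots$ be a list, with $D_1=D_2=P^+$ and repetitions allowed, of the following subalgebras:
\begin{itemize}
\item $P^+$, $1\ot P$ and $B$;
\item $(\C p+\C(1-p))\ot B$, for finitely many rank one projections $p$ that generate $\M_3(\C)$;
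\item $\{e_{11}\ot x+(1-e_{11})\ot\theta(x)\mid x\in D_\theta\}$, for $\theta\in\Theta$.
\end{itemize}
They all contain $B$. An automorphism that preserves the algebras of the second kind preserves their centers and hence fixes each $p$. So the automorphisms of $P^+$ that preserve every $D_j$ are exactly the $\id\ot\be$ with $\be\in\Aut(P,\Theta)$.

Take $F\subset H$ and $\Lambda$ from Theorem \ref{thm.cios}, and let $C$ be the abelian kernel of $\Lambda\to H$. Let $t_1,t_2,\ldots$ be a basis of $F$ and put $F_0=\langle t_1,t_2\rangle$. Denote by $\Lambda_0\subset\Lambda_1\subset\Lambda$ the preimages of $F_0\subset F$.

The edges $(h,ht_j)$ turn $H$ into a forest whose components are the cosets $hF$. Place a copy $P_h$ of $P^+$ at each $h\in H$. In each component, form the free product of these copies along the tree, amalgamating $P_h$ and $P_{ht_j}$ over their copies of $D_j$. This is an increasing union of iterated amalgamated free products, and the algebras on the two sides of the edge $(h,ht_j)$ are free over $D_j$. Denote by $P_F$ the algebra of the component $F$, and by $\widetilde P$ the free product over $B$ of the algebras of all components. The group $\Lambda$ acts on $\widetilde P$ through left translation on $H$. We set
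$$M=\widetilde P\rtimes\Lambda\qquad\text{and}\qquad Q=\cL(\Lambda)\;,$$
and identify $P^+$ with $P_e$. Reduced words give the usual decomposition
$$M=M_1*_{M_0}M_2\quad\text{with}\quad M_1=P_F\rtimes\Lambda_1\;,\quad M_0=B\ot\cL(\Lambda_1)\;,\quad M_2=B\ot Q\;.$$
Since $\Lambda_1\cong C\rtimes F$, the algebras $M_1$ and $M_0$ are soft.

For $\be\in\Aut(P,\Theta)$, define $\tilde\be$ as $\id\ot\be$ on every $P_h$ and as the identity on $Q$. This is a continuous homomorphism and satisfies statement 1, the subalgebra being generated by $\M_3(\C)$ and $Q$.

\begin{lemma}\label{lem.comm}
We have $P_e\subset\cL(\Lambda_0)'\cap M\subset P_e\ot\cL(C)$ and $Q'\cap M=B$. In particular, $M$ is a II$_1$ factor.
\end{lemma}
\begin{proof}
The $P_h$ with $h\in F_0$ are all identified with $P_e$, which gives the first inclusion. Let $x$ commute with $\cL(\Lambda_0)$. By malnormality, every $h\in H-\{e\}$ has infinitely many $F_0$-conjugates. So the Fourier coefficients of $x$ vanish outside $C$, and $x$ is an $F_0$-invariant element of $\widetilde P\ot\cL(C)$.

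For $S\subset H$, let $P_S$ be generated by $P_e$ and the $P_h$, $h\in S$. Given $\eps>0$, take $S$ finite such that $x$ lies within $\eps$ of $P_S\ot\cL(C)$ in $\|\cdot\|_2$. The group $F_0$ acts freely on $(H/F)-\{F\}$. So we can choose $g\in F_0$ such that $S$ and $gS$ meet no common coset other than $F$, and such that an edge of the subtree $F_0$ separates $S\cap F$ from $g(S\cap F)$. The algebra on that edge is $P_e$. Hence $P_S$ and $P_{gS}$ are free over $P_e$. As $x$ also lies within $\eps$ of $P_{gS}\ot\cL(C)$, it lies within $2\eps$ of $P_e\ot\cL(C)$.

If $x$ commutes with $Q$, then moreover $x\in\widetilde P$, because $\Lambda$ is ICC. So $x\in P_e\cap P_h=B$, for any $h\notin F$.
\end{proof}

\begin{lemma}\label{lem.locate}
Let $\hat M$ be constructed in the same way from a group $\hat\Lambda$ of Theorem \ref{thm.cios}, and let $\pi:M\to\hat M^t$ be an isomorphism. Then $\Lambda=\hat\Lambda$. If $t=1$, there is a unitary $u$ such that $(\Ad u)\circ\pi$ is the identity on $Q$.
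\end{lemma}
\begin{proof}
Realize $\hat M^t=p\hat M^np$ with $p\in\hat Q^n$. By (T3) and softness of $\hat M_1$, we have $\pi(Q)\prec\hat M_2$. Take $\psi:Q\to\hat M_2^k$ and $v$ with $\pi(x)v=v\psi(x)$ for $x\in Q$. Since $\hat M_0$ is soft, (P1) applies to $\psi(Q)$. The elements of $v^*\pi(B)v$ commute with $\psi(Q)$, so that $v^*\pi(M_2)v\subset\hat M_2^k$. By Lemma \ref{lem.comm}, $vv^*\in\pi(B)$.

As $\pi(M_2)$ and $\hat M_2$ are II$_1$ factors, we can multiply $v$ on the left by partial isometries of $\pi(M_2)$, take a direct sum, and multiply on the right by a partial isometry over $\hat M_2$, so as to obtain a unitary. We may thus assume that $\pi(M_2)\subset\hat M_2^t$. By symmetry, there is a unitary $w$ with $w\hat M_2^tw^*\subset\pi(M_2)$. Then $w\pi(M_2)w^*\subset\pi(M_2)$, and (P1) gives $w\in\pi(M_2)$. Hence
$$\pi(B)\ot\pi(Q)=(B\ot\hat Q)^t\;.$$

By (T1), $\pi(Q)\prec\hat Q$ inside $B\ot\hat Q$. By (P2), there is a decomposition $(B\ot\hat Q)^t=B^{t/s}\ot\hat Q^s$ with $\pi(Q)\subset\hat Q^s$. Put $R_0=\pi(Q)'\cap\hat Q^s$. Then $\pi(B)=B^{t/s}\ot R_0$ and $\hat Q^s=\pi(Q)\ot R_0$. So $R_0$ is a soft factor with property~(T), and hence a matrix algebra. Changing $s$, we may assume that $\pi(Q)=\hat Q^s$.

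By Theorem \ref{thm.cios}, $\Lambda=\hat\Lambda$ and $s=1$. If $t=1$, the decomposition is unitarily conjugate to the original one. We can then arrange that $\pi(Q)=Q$, and every automorphism of $Q$ is inner.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.rigid}]
By Lemma \ref{lem.locate}, different groups $\Lambda$ give non stably isomorphic factors, and it suffices to prove statement 2 for $\al\in\Aut M$ with $\al|_Q=\id$.

By Lemma \ref{lem.comm}, $\al$ preserves $B$ and $P_e\ot\cL(C)$. It fixes $\cL(C)=L^\infty(\widehat C)$ pointwise. So on $P_e\ot\cL(C)$, it is given by a measurable field $(\al_\chi)_{\chi\in\widehat C}$ of automorphisms of $P^+$. Since $\al$ fixes $Q$, it also preserves
$$(P_e\ot\cL(C))\cap(P_{t_j}\ot\cL(C))=D_j\ot\cL(C)\;.$$
Hence almost every $\al_\chi$ preserves all $D_j$ and is of the form $\id\ot\be_\chi$ with $\be_\chi\in\Aut(P,\Theta)$. Now $\be_\chi|_B=\al|_B$ does not depend on $\chi$. By the injectivity assumption, $\be_\chi$ equals a fixed $\be$ almost everywhere. So $\al=\tilde\be$.

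Finally, if $\Ad u_k\to\tilde\be$, the $u_k$ asymptotically commute with $Q$. By property~(T) and Lemma \ref{lem.comm}, $\|u_k-E_B(u_k)\|_2\to0$. Statement 3 holds with $b_k=E_B(u_k)$.
\end{proof}

\section{Computation of the symmetry group}\label{sec.comp}

Fix a Polish group $G$ and take $A_0,\Theta_0,\cG,N$ from Theorem \ref{thm.cover}. Put $A=A_0\ot\cL(N)$ and denote by $x_n$, $n\in N$, the canonical unitaries of this copy of $\cL(N)$. The formula $g(x_n)=x_{gng^{-1}}$ extends the action of $\cG$ to $A$. The extended action is continuous because centralizers are open. Using the diagonal action, we set
$$P=(A\ot A)\rtimes N\qquad\text{and}\qquad B=\{u_n\mid n\in N\}''\;,$$
where the $u_n$ implement the crossed product. The algebra $P$ is soft. The group $\cG$ acts continuously on $P$ by $g(au_n)=g(a)u_{gng^{-1}}$, and $n\in N$ acts as $\Ad u_n$.

Consider the following $\cG$-equivariant isomorphisms between subalgebras of $A\ot A$:
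\begin{itemize}
\item the map $a\ot1\mapsto1\ot a$ on $A\ot1$;
\item the identity of $A_0\ot1$, and the elements of $\Theta_0$ acting there;
\item the map $x_n\ot1\mapsto x_n\ot x_n$ on $\cL(N)\ot1$.
\end{itemize}
Let $\Theta$ consist of their natural extensions to the crossed products by $N$, of $\id_B$, and of one more map $\si$, defined as follows. Write $x_n$ for $x_n\ot1$. The unitaries $x_nu_m$ form a group, which is identified with $N\times N$ by $x_nu_m\mapsto(nm,m)$. The flip of $N\times N$ induces a $\cG$-equivariant automorphism $\si$ of $(\cL(N)\ot1)\rtimes N$ satisfying
\begin{equation}\label{eq.sigma}
\si(u_n)=u_n\quad\text{and}\quad x_n\si(x_n)=u_n\;.
\end{equation}
We have $\cG\subset\Aut(P,\Theta)$.

We identify $L^2(P)$ with $L^2(A\ot A)\ot L^2(B)$ through $ay\leftrightarrow a\ot y$. Given a projection valued measure $E$ acting on $L^2(B)$, we write $\mu_y=\langle E(\cdot)y,y\rangle$.

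\begin{proposition}\label{prop.spectral}
For every $\al\in\Aut(P,\Theta)$, there is a projection valued measure $E$ on $\cG$, acting on $L^2(B)$, such that the following holds for $y\in L^2(B)$ and $n,m\in N$.
\begin{enumerate}
\item[(a)] $y\al(a)=\int g(a)\ot dE(g)y$ for all $a\in A\ot A$. In particular,
$$\|y\al(a)-ay\|_2^2=\int\|g(a)-a\|_2^2\;d\mu_y(g)\;.$$
\item[(b)] If $\mu_y$ is concentrated on $\{g\mid gng^{-1}=m\}$, then $y\al(u_n)=u_my$.
\item[(c)] The measure associated with $u_my\al(u_n)$ is the image of $\mu_y$ under $g\mapsto mgn$.
\end{enumerate}
\end{proposition}
\begin{proof}
Since $\al(B)=B$, the formula $W(a\ot y)=y\al(a)$ defines a unitary on $L^2(A\ot A)\ot L^2(B)$. The automorphism $\al$ preserves $(A\ot1)\rtimes N$ and $(1\ot A)\rtimes N$ and commutes with their identification. So $W$ restricts, on both of these subspaces, to one and the same unitary $V$ of $L^2(A)\ot L^2(B)$.

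Multiply $y$ on the right by the commuting elements $\al(a\ot1)$ and $\al(1\ot a')$, in both orders. In leg notation, this gives
$$W=V_{23}V_{13}=V_{13}V_{23}\;.$$
As $V$ is unitary, $V_{13}$ commutes with $V_{23}^*$ as well. Hence the slices $(\omega\ot\id)(V)$ generate an \emph{abelian} von Neumann algebra $\cZ$ on $L^2(B)$, and $V\in\B(L^2(A))\ot\cZ$. We view $V$ as a measurable field of unitaries $V_z$ on $L^2(A)$, indexed by the spectrum of $\cZ$.

{\bf Claim.} Almost every $V_z$ is implemented by an automorphism of $A$.

For $a\in A$, let $R_a$ be right multiplication by $\al(a\ot1)$ on $L^2(A)\ot L^2(B)$. We have $R_a(c\ot y)=(c\ot1)V(a\ot y)$ for $c\in A$. So $R_a$ commutes with $1\ot\cZ'$ and with the left action of $A$. It is therefore a field of right multiplications by elements of $A$, and these elements are the $V_za$. From $R_{aa'}=R_{a'}R_a$ and $R_{a^*}=R_a^*$, it follows that almost every $V_z$ is a unital $*$-homomorphism on a fixed countable dense $*$-subalgebra of $A$ over $\mathbb Q(i)$. Since $V_z$ is unitary, the claim follows.

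We thus get a projection valued measure $E$ on $\Aut A$, uniquely determined by $V$, such that
$$V=\int\be\ot dE(\be)\quad\text{and}\quad W=\int\be\ot\be\ot dE(\be)\;.$$
Let $\theta:D_\theta\to R_\theta$ be one of the maps between subalgebras of $A\ot A$ listed above. Its extension to $D_\theta\rtimes N$ is $B$-bimodular and acts as $\theta\ot1$ on $L^2(D_\theta)\ot L^2(B)$. So $W$ maps this subspace onto itself and commutes with $\theta\ot1$. Hence, for $E$-almost every $\be$, the automorphism $\be\ot\be$ preserves $D_\theta$ and commutes with $\theta$.

For such $\be$, we have $\be|_{A_0}\in\cG$. Also, $\be|_{\cL(N)}$ commutes with the comultiplication and therefore permutes the $x_n$. So $E$ is a measure on $\cG\times\Aut N$, where $(g,\delta)$ acts as $g$ on $A_0$ and by $x_n\mapsto x_{\delta(n)}$.

Left multiplication by $u_m$ on $L^2(A)\ot L^2(B)$ is the tensor product of the action of $m$ on $L^2(A)$ and of left multiplication on $L^2(B)$. Moreover, $y\al(u_n)\al(a)=y\al(n(a))\al(u_n)$. By uniqueness of $E$, these two facts give (c), with $N$ embedded in $\cG\times\Aut N$ by $n\mapsto(n,\Ad n)$.

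Suppose that $\mu_y$ is concentrated on $\{\delta(n)=m\}$. Then $y\al(x_n)=x_my$. Applying $\si$, which is $B$-bimodular and commutes with $\al$, we get $y\al(\si(x_n))=\si(x_m)y$. By \eqref{eq.sigma},
\begin{equation}\label{eq.exact}
y\al(u_n)=y\al(x_n)\al(\si(x_n))=x_m\si(x_m)y=u_my\;.
\end{equation}

Finally, let $(g,\delta)$ belong to the support of $E$ and put $m=\delta(n)$. For every sufficiently small neighborhood $O$ of $(g,\delta)$, a nonzero $y\in E(O)L^2(B)$ satisfies \eqref{eq.exact}. By (c), $On\cap mO\ne\emptyset$. Hence $gn=mg$, i.e.\ $\delta(n)=gng^{-1}$. So $E$ is a measure on $\cG$, and (a), (b), (c) hold.
\end{proof}

\begin{lemma}\label{lem.faithful}
The restriction map $\Aut(P,\Theta)\to\Aut B$ is injective.
\end{lemma}
\begin{proof}
Suppose that $\al|_B=\id$. Fix $l$. There are countably many homomorphisms $\varphi:K_l\to N$. For each of them, put
$$y=E\bigl(\{g\mid gkg^{-1}=\varphi(k)\ \text{for all}\ k\in K_l\}\bigr)\,1\;.$$
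By (b), $y=u_{\varphi(k)}^*yu_k$. So the Fourier coefficients of $y$ at the elements $\varphi(k)^{-1}k$ all equal $\tau(y)=\|y\|_2^2$. If $y\ne0$, there are only finitely many such elements, and $\varphi$ is the identity on a subgroup of finite index.

Thus $\mu_1$-almost every $g$ centralizes a finite index normal subgroup $K_l'\subset K_l$, for every $l$. Given such a $g$ and $n\in N$, take $l$ with $n,gng^{-1}\in K_l$. Then $n^{-1}gng^{-1}$ centralizes $K_l'$ and is trivial, because $K_l$ is ICC. So $g$ centralizes $N$, which means that $g=e$. By (a), $\al$ is the identity on $A\ot A$.
\end{proof}

Theorem \ref{thm.rigid} now applies. Let $M$ be any of the factors it provides.

\begin{lemma}\label{lem.approx}
For every $\al\in\Aut(P,\Theta)$, there is $g\in\cG$ such that $\tilde\al\circ\tilde g^{-1}$ is approximately inner.
\end{lemma}
\begin{proof}
Replacing $\al$ by $\al\circ g^{-1}$ translates $E$ on the right by $g^{-1}$. We may therefore assume that $e$ lies in the support of $E$, and we prove that $\tilde\al$ is approximately inner.

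Let $O$ be a neighborhood of $e$ in $\cG$ and $\eps>0$. Take $l$ such that $c_i:=c_{l,i}\in O$ for all $i$. The centralizer of $K_l$ is open. So there is a unit vector $y\in L^2(B)$ such that $\mu_y$ is concentrated on the intersection of $O$ with this centralizer. By (b), $yy^*\in L^1(B)$ commutes with the $u_k$, $k\in K_l$, and $y^*y$ commutes with the $\al(u_k)$.

By Theorem \ref{thm.cover}.3, $\Ad u_{c_i}\to E_{\cL(K_l)}$ pointwise weakly on $L^1(B)$; it suffices to check this on the $u_n$. Since $K_l$ is ICC, $E_{\cL(K_l)}(yy^*)=1$. Thus $u_{c_i}yy^*u_{c_i}^*\to1$ weakly. In the same way, $\al(u_{c_i})^*y^*y\,\al(u_{c_i})\to1$ weakly. Passing to convex combinations, we find finitely supported probability vectors $(p_i)$ and $(p_j')$ such that the vectors
$$\zeta_{ij}=\sqrt{p_ip_j'}\;u_{c_i}\,y\,\al(u_{c_j})$$
satisfy
\begin{equation}\label{eq.tracial}
\Bigl\|\sum_{i,j}\zeta_{ij}\zeta_{ij}^*-1\Bigr\|_1<\eps\quad\text{and}\quad\Bigl\|\sum_{i,j}\zeta_{ij}^*\zeta_{ij}-1\Bigr\|_1<\eps\;.
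\end{equation}
By (c), their measures are concentrated on $O^3$.

View $(\zeta_{ij})$ as a unit vector in a multiple of $L^2(M)$. Letting $O$ shrink to $e$ and $\eps\to0$, we get a sequence $\zeta^{(k)}$ of such vectors. We claim that
$$\|x\zeta^{(k)}-\zeta^{(k)}\tilde\al(x)\|\to0\quad\text{for all}\ x\in M\;.$$
For $x\in A\ot A$, this follows from (a). For $x=u_n$, it follows from (b). For $x$ in the subalgebra of Theorem \ref{thm.rigid}.1, it is trivial. So it holds on a dense $*$-subalgebra of $M$. By \eqref{eq.tracial}, both $\|x\zeta^{(k)}\|$ and $\|\zeta^{(k)}x\|$ tend to $\|x\|_2$ for every $x\in M$. The claim follows.

Given finitely many unitaries in $M$, a suitable component of $\zeta^{(k)}$, normalized and with $k$ large, then satisfies the condition in (C1).
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.main}]
Consider the continuous homomorphism $\cG\to\oOut M$ given by $g\mapsto\tilde g$. It is surjective by Theorem \ref{thm.rigid}.2 and Lemma \ref{lem.approx}. For $n\in N$, we have $\tilde n=\Ad u_n$, so the kernel contains $\overline N$.

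Conversely, let $\tilde g$ be approximately inner and take $b_k=\sum_nb_k(n)u_n$ as in Theorem \ref{thm.rigid}.3. For every $a\in A_0\ot1$,
$$\sum_{n\in N}|b_k(n)|^2\,\|g(a)-n(a)\|_2^2=\|g(a)b_k-b_ka\|_2^2\to0\;,$$
while $\sum_n|b_k(n)|^2\to1$. Summing over finitely many $a$ at a time, we conclude that $g\in\overline N$. By the open mapping theorem, $\oOut M\cong\cG/\overline N\cong G$.
\end{proof}

\section{An obstruction for full factors}\label{sec.obstr}

We denote by $[\N]^k$ the set of sequences $a=(a_1<\cdots<a_k)$ in $\N$. The pair $(a,b)$ is called \emph{interlaced} if $a_1<b_1<a_2<\cdots<a_k<b_k$, and \emph{separated} if $a_k<b_1$.

\begin{theorem}\label{thm.local}
Let $M$ be a full II$_1$ factor. There is a neighborhood $U$ of $e$ in $\Out M$ with the following property. For every neighborhood $V$ of $e$, there is a neighborhood $V'$ of $e$ such that, for all $k$, no family $(g_a)_{a\in[\N]^k}$ in $U$ satisfies both
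$$g_a^{-1}g_b\in V'\ \text{for all interlaced}\ (a,b)\;,\qquad g_a^{-1}g_b\notin V\ \text{for all separated}\ (a,b)\;.$$
\end{theorem}

The following lemma is essentially due to Jones \cite{Jon}. We include its short proof.

\begin{lemma}\label{lem.jones}
For every neighborhood $V$ of $e$ in $\Out M$, there are a finite set of unitaries $S\subset M$ and $\kappa<1$ such that the operator
$$T_\be:L^2(M)\to L^2(M):\xi\mapsto\frac1{|S|}\sum_{w\in S}\be(w)\xi w^*$$
has norm at most $\kappa$ whenever the class of $\be\in\Aut M$ lies outside $V$.
\end{lemma}
\begin{proof}
Choose $S$ containing $1$ and the unitaries of (C2), and so large that every automorphism moving $S$ sufficiently little in $\|\cdot\|_2$ has its class in $V$. Suppose that $\|T_{\be_j}\xi_j\|_2\to1$ for unit vectors $\xi_j$. Since $1\in S$, uniform convexity gives $\|\be_j(w)\xi_jw^*-\xi_j\|_2\to0$ for all $w\in S$. So $w|\xi_j|^2w^*-|\xi_j|^2\to0$ in $L^1(M)$. By the Powers--St{\o}rmer inequality and (C2), $\||\xi_j|-1\|_2\to0$. Write $\xi_j=u_j|\xi_j|$ with $u_j$ unitary. Then $\|u_j^*\be_j(w)u_j-w\|_2\to0$ for all $w\in S$, and the class of $\be_j$ eventually lies in $V$.
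\end{proof}

\begin{proof}[Proof of Theorem \ref{thm.local}]
By (C2), there is a symmetric neighborhood $O$ of $\id$ in $\Aut M$ such that $\Ad u\in O^3$ implies that $u$ lies within $1/6$ of a scalar unitary in $\|\cdot\|_2$. Then
\begin{equation}\label{eq.uniform}
\|uxu^*-x\|_2\le1/3\quad\text{for \emph{all} unitaries}\ x\in M\;.
\end{equation}
Let $U$ be the image of $O$ in $\Out M$, and choose a lift $\al_g\in O$ of every $g\in U$.

Given $V$, take $S$ and $\kappa$ from Lemma \ref{lem.jones} and choose $m$ with $\kappa^m\le1/2$. Equip $S^m$ with the uniform probability measure and define unit vectors
$$\Phi(g)\in L^2(S^m;L^2(M))\;,\qquad\Phi(g)(w_1,\ldots,w_m)=\al_g(w_1\cdots w_m)\;.$$
For $\be=\al_g^{-1}\al_h$, we have $\langle\Phi(h),\Phi(g)\rangle=\tau(T_\be^m(1))$. Therefore
\begin{equation}\label{eq.far}
|\langle\Phi(h),\Phi(g)\rangle|\le1/2\quad\text{if}\ g^{-1}h\notin V\;.
\end{equation}

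Let $O'\subset O$ be a neighborhood of $\id$ whose elements move each product $w_1\cdots w_m$ by at most $1/6$, and let $V'$ be its image. If $g,h\in U$ and $g^{-1}h\in V'$, then $\al_g^{-1}\al_h=(\Ad u)\circ\be'$ with $\be'\in O'$ and $\Ad u\in O^3$. By \eqref{eq.uniform}, $\|\Phi(g)-\Phi(h)\|\le1/2$. Thus
\begin{equation}\label{eq.near}
\operatorname{Re}\langle\Phi(h),\Phi(g)\rangle\ge7/8\quad\text{if}\ g^{-1}h\in V'\;.
\end{equation}

Suppose that a family $(g_a)$ as in the statement exists. Fix a free ultrafilter $\omega$ on $\N$ and consider the iterated weak limit
$$v=\lim_{a_1\to\omega}\cdots\lim_{a_k\to\omega}\Phi(g_a)\;.$$
Take the iterated limit of $\langle\Phi(g_b),\Phi(g_a)\rangle$ over the $2k$ indices, the larger indices being taken to the limit first. The scalar product is separately weakly continuous. So the result is $\|v\|^2$, both for the interlaced and for the separated ordering. By \eqref{eq.near} and \eqref{eq.far}, we get $7/8\le\|v\|^2\le1/2$, which is absurd.
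\end{proof}

\section{Examples and computations}\label{sec.ex}

\subsection{Groups that are not outer automorphism groups}

\begin{proof}[Proof of Theorem \ref{thm.obstr}]
1. Suppose that $c_0\subset\Out M$ as a topological group. Take $U$ from Theorem \ref{thm.local} and $r>0$ such that $U$ contains the closed ball of radius $r$. Choose $V$ such that $V\cap c_0$ lies in the open ball of radius $r$. Put
$$g_a=\frac rk\sum_{j=1}^k1_{[1,a_j]}\in c_0\;.$$
Then $\|g_a\|=r$. The norm of $g_b-g_a$ is $r/k$ for interlaced pairs and $r$ for separated pairs. For large $k$, this contradicts Theorem \ref{thm.local}.

2. Let $\rho:\Homeo\to\Out M$ be a nontrivial homomorphism. It is injective because $\Homeo$ is simple (see \cite{Ghy}). It is continuous, because every homomorphism from $\Homeo$ to a separable topological group is continuous \cite{RS}. Take $U$ from Theorem \ref{thm.local} and an arc, identified with $[0,1]$, so short that $\rho$ maps all homeomorphisms supported in it into $U$.

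Write $[x,y]=xyx^{-1}y^{-1}$. Choose noncommuting homeomorphisms $x,y$ supported in $J=(1/3,2/3)$. Then
$$V=\{g\in\Out M\mid[[\rho(x),g],\rho(y)]\ne\rho([x,y])\}$$
is an open neighborhood of $e$. If $f(J)\cap J=\emptyset$, then $fxf^{-1}$ commutes with $x$ and $y$. Hence $[[x,f],y]=[x,y]$ and $\rho(f)\notin V$.

Fix a strictly increasing sequence $(p_n)$ in $(0,1)$. For $k\ge2$ and $a\in[\N]^k$, let $f_a$ be the piecewise linear homeomorphism of $[0,1]$ that maps $j/(k+1)$ to $p_{a_j}$, for $1\le j\le k$. If $(a,b)$ is interlaced, $f_a^{-1}f_b$ maps $j/(k+1)$ into the interval between $j/(k+1)$ and $(j+1)/(k+1)$. It thus moves every point by at most $2/(k+1)$. If $(a,b)$ is separated, $f_a^{-1}f_b$ maps $1/(k+1)$ beyond $k/(k+1)$, and so moves $J$ off itself. For large $k$, the family $g_a=\rho(f_a)$ contradicts Theorem \ref{thm.local}.

3. Suppose that $\Out M\cong\Homeo$. By statement 2, $M$ is not full. The nontrivial normal subgroup $\overline{\Inn M}/\Inn M$ is then all of $\Out M$, and in particular it is not abelian. By (C3), $M\cong M\ot R$. So $\Out M$ contains $\Out R$, which contains $(\Z/2\Z)^2$. But all finite subgroups of $\Homeo$ are cyclic.
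\end{proof}

It follows that no group containing $\Homeo$ or $c_0$ as a topological subgroup is the outer automorphism group of a full II$_1$ factor. This applies to the Banach space $C[0,1]$ and to every universal Polish group, such as the isometry group of the Urysohn space. By Theorem \ref{thm.main}, all of them are of the form $\oOut M$.

\subsection{A full factor beyond the centralizer groups}

\begin{proof}[Proof of Proposition \ref{prop.exotic}]
By \cite{Ban}, the infinite dimensional separable real Hilbert space $\mathcal H$ has a discrete subgroup $K$ such that $\mathcal H/K$ has no nontrivial continuous unitary representation. Let $(W(\xi))_{\xi\in\mathcal H}$ be the canonical Gaussian process on a probability space $\Omega$. Let $\mathcal H$ act on $A=L^\infty(\Omega\times\T)$, trivially on $L^\infty(\Omega)$ and by $\xi(z)=e^{iW(\xi)}z$ on the coordinate $z$ of $\T$. Then $\|\xi(z)-z\|_2^2=2-2e^{-\|\xi\|^2/2}$. Put
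$$M=A^{\ot\F_2}\rtimes(\F_2\times K)\;,$$
where $\F_2$ acts by the Bernoulli shift and $K$ acts diagonally. We view $z$ in the tensor factor indexed by $e$. The diagonal action of $\mathcal H$ extends to $M$, trivially on $\cL(\F_2\times K)$, and $K$ acts by inner automorphisms.

Conjugation by $\F_2$ permutes an orthonormal basis of $L^2(M)\ominus L^2(\cL(K))$ with amenable stabilizers. It therefore has spectral gap on that space. For $b=\sum_kb_ku_k\in L^2(\cL(K))$ and $\xi\in\mathcal H$,
$$\|\xi(z)b-bz\|_2^2=\sum_{k\in K}|b_k|^2\,\|\xi(z)-k(z)\|_2^2\;.$$
Taking $\xi=0$ and using that $K$ is discrete, we see that $M$ is a factor satisfying the inequality in (C2). So $M$ is full. If $\xi$ acts as $\Ad b$, then $b$ commutes with $\F_2$, so that $b\in\cL(K)$, and the same formula gives $\xi\in K$. Hence $\mathcal H/K$ embeds continuously in $\Out M$, and it lies in the kernel of every continuous unitary representation.
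\end{proof}

\begin{remark}
The factors of Theorem \ref{thm.main} are never full, since the unitaries $u_{c_{l,1}}$ form a nontrivial central sequence. For a centralizer group, the realization by a full factor in \cite{Dep,PV2} thus remains the sharper statement. By Proposition \ref{prop.exotic} and Theorem \ref{thm.obstr}, the groups $\Out M$ with $M$ full form a class strictly between the centralizer groups and all Polish groups. We do not know whether this class contains every closed subgroup of the unitary group.
\end{remark}

\begin{thebibliography}{CIOS}
\bibitem[Ban]{Ban} {\sc W. Banaszczyk}, On the existence of exotic Banach--Lie groups. {\it Math. Ann.} {\bf 264} (1983), 485--493.

\bibitem[BH]{BH} {\sc M.R. Bridson \& A. Haefliger}, Metric spaces of non-positive curvature. Springer, Berlin, 1999.

\bibitem[Che]{Che} {\sc V. Chepoi}, Graphs of some CAT(0) complexes. {\it Adv. in Appl. Math.} {\bf 24} (2000), 125--179.

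\bibitem[CIOS]{CIOS} {\sc I. Chifan, A. Ioana, D. Osin \& B. Sun}, Wreath-like products of groups and their von Neumann algebras II: Outer automorphisms. {\tt arXiv:2304.07457}

\bibitem[C1]{C2} {\sc A. Connes}, Outer conjugacy classes of automorphisms of factors. {\it Ann. Sci. \'Ecole Norm. Sup.} {\bf 8} (1975), 383--419.

\bibitem[C2]{C3} {\sc A. Connes}, Classification of injective factors. {\it Ann. of Math.} {\bf 104} (1976), 73--115.

\bibitem[CJ]{CJ} {\sc A. Connes \& V.F.R. Jones}, Property (T) for von Neumann algebras. {\it Bull. London Math. Soc.} {\bf 17} (1985), 57--62.

\bibitem[DGO]{DGO} {\sc F. Dahmani, V. Guirardel \& D. Osin}, Hyperbolically embedded subgroups and rotating families in groups acting on hyperbolic spaces. {\it Mem. Amer. Math. Soc.} {\bf 245} (2017), no.~1156.

\bibitem[Dep]{Dep} {\sc S. Deprez}, Explicit examples of equivalence relations and factors with prescribed fundamental group and outer automorphism group. {\tt arXiv:1010.3612}

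\bibitem[FV]{FV} {\sc S. Falgui\`eres \& S. Vaes}, Every compact group arises as the outer automorphism group of a II$_1$ factor. {\it J. Funct. Anal.} {\bf 254} (2008), 2317--2328.

\bibitem[GP]{GP} {\sc S. Gao \& V. Pestov}, On a universality property of some abelian Polish groups. {\it Fund. Math.} {\bf 179} (2003), 1--15.

\bibitem[Ghy]{Ghy} {\sc \'E. Ghys}, Groups acting on the circle. {\it Enseign. Math.} {\bf 47} (2001), 329--407.

\bibitem[IPP]{IPP} {\sc A. Ioana, J. Peterson \& S. Popa}, Amalgamated free products of weakly rigid factors and calculation of their symmetry groups. {\it Acta Math.} {\bf 200} (2008), 85--153.

\bibitem[Jon]{Jon} {\sc V.F.R. Jones}, Central sequences in crossed products of full factors. {\it Duke Math. J.} {\bf 49} (1982), 29--33.

\bibitem[Kal]{Kal} {\sc N.J. Kalton}, Coarse and uniform embeddings into reflexive spaces. {\it Q. J. Math.} {\bf 58} (2007), 393--414.

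\bibitem[Meg]{Meg} {\sc M. Megrelishvili}, Every semitopological semigroup compactification of the group $H_+[0,1]$ is trivial. {\it Semigroup Forum} {\bf 63} (2001), 357--370.

\bibitem[NV]{NV} {\sc S. Novac \& S. Vaes}, Outer automorphism groups of III$_1$ factors. {\tt arXiv:2612.03926}

\bibitem[Osi]{Osi} {\sc D. Osin}, Acylindrically hyperbolic groups. {\it Trans. Amer. Math. Soc.} {\bf 368} (2016), 851--888.

\bibitem[OP]{OP} {\sc N. Ozawa \& S. Popa}, Some prime factorization results for type II$_1$ factors. {\it Invent. Math.} {\bf 156} (2004), 223--234.

\bibitem[Pop]{P1} {\sc S. Popa}, On a class of type II$_1$ factors with Betti numbers invariants. {\it Ann. of Math.} {\bf 163} (2006), 809--899.

\bibitem[PV1]{PV1} {\sc S. Popa \& S. Vaes}, Strong rigidity of generalized Bernoulli actions and computations of their symmetry groups. {\it Adv. Math.} {\bf 217} (2008), 833--872.

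\bibitem[PV2]{PV2} {\sc S. Popa \& S. Vaes}, W$^*$-rigidity paradigms for embeddings of II$_1$ factors. {\it Comm. Math. Phys.} {\bf 395} (2022), 907--961.

\bibitem[RS]{RS} {\sc C. Rosendal \& S. Solecki}, Automatic continuity of homomorphisms and fixed points on metric compacta. {\it Israel J. Math.} {\bf 162} (2007), 349--371.

\bibitem[Sag]{Sag} {\sc M. Sageev}, Ends of group pairs and non-positively curved cube complexes. {\it Proc. London Math. Soc.} {\bf 71} (1995), 585--617.

\bibitem[Usp]{Usp} {\sc V.V. Uspenskij}, Unitary representability of free abelian topological groups. {\tt arXiv:math/0604253}

\bibitem[V1]{V1} {\sc S. Vaes}, Explicit computations of all finite index bimodules for a family of II$_1$ factors. {\it Ann. Sci. \'Ec. Norm. Sup\'er.} {\bf 41} (2008), 743--788.

\bibitem[V2]{V2} {\sc S. Vaes}, Every locally compact group is the outer automorphism group of a II$_1$ factor. {\tt arXiv:2403.20299}
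\end{thebibliography}
\end{document}
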